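\documentclass[10pt, a4paper, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fp{\mathfrak{p}}
\newcommand\cU{\mathcal{U}}
\newcommand\cX{\mathcal{X}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\cond}{cond}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\title{Elliptic curves with an isogeny, ordered by conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $X^{3/4+o(1)}$ elliptic curves over $\QQ$ of conductor at most $X$ have a rational isogeny of prime degree, and we find asymptotic formulae for cyclic isogenies of degree $4$, $6$, $8$ and $12$. The height is unrestricted, and neither the $abc$ conjecture nor Vojta's conjecture is used.
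\end{abstract}

\maketitle

\section{Introduction}

Heuristics of Watkins~\cite{Wat} predict that about $X^{5/6}$ elliptic curves over $\QQ$ have conductor at most $X$, and that those with torsion or an isogeny are negligible among them. Let $I_N(X)$ be the number of isomorphism classes of pairs $(E,G)$, where $E/\QQ$ has conductor $\cond(E)\le X$ and $G\subset E(\overline\QQ)$ is a Galois-stable cyclic subgroup of order $N$.

The number of all curves is $\gg X^{5/6}$ by Fouvry, Nair and Tenenbaum~\cite{FNT}, and $\ll X^{1+\eps}$ by Duke and Kowalski~\cite{DK}. We know of no better unconditional upper bound for $I_2(X)$ or even $I_4(X)$. The difficulty is to control curves of small conductor and large height. Xiao~\cite{Xiao} counted certain curves with a $2$-torsion point under a bound on the Szpiro ratio. Recently, Jeong, Oh and Park~\cite{JOP} deduced the asymptotic formula for all curves from Vojta's conjecture. Barquero-Sanchez~\cite{BS} treated every torsion group, assuming either a consequence of that conjecture or a bound on the height.

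\begin{theorem}\label{thm:upper}
We have
\[X^{3/4}\ll I_2(X)\ll X^{3/4+\eps},\qquad I_3(X)\ll X^{3/4+\eps},\qquad I_N(X)\ll X^{1/2+\eps}\quad(N\ge5).\]
In particular, when ordered by conductor, almost all elliptic curves over $\QQ$ have trivial torsion and are alone in their isogeny class.
\end{theorem}

Twisting a single curve shows that the exponent $1/2$ is sharp for every $N\ge 5$ that occurs.

\begin{theorem}\label{thm:asymp}
There are positive constants $\delta$ and $c_N$ such that
\begin{align*}
I_4(X)&=c_4X^{2/3}+O(X^{2/3-\delta}),\\
I_N(X)&=c_NX^{1/2}\log X+O(X^{1/2})\qquad(N=6,8),\\
I_{12}(X)&=c_{12}X^{1/2}+O(X^{1/3}).
\end{align*}
In particular, the number of curves with full rational $2$-torsion and conductor at most $X$ is $\frac16c_4X^{2/3}+O(X^{2/3-\delta})$.
\end{theorem}

Underlying Theorem~\ref{thm:asymp} is a count of \emph{triples}, by which we mean solutions of $a+b=c$ in coprime positive integers.

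\begin{theorem}\label{thm:abc}
For some $\delta>0$, the number of triples with $\rad(abc)\le R$ is
\[\frac{\Gamma(1/3)^2}{2\,\Gamma(2/3)}\prod_p\Big(1-\frac1p\Big)\Big(1+\frac1p+\frac3{p^{4/3}}+\frac3{p^{5/3}}\Big)R^{2/3}+O(R^{2/3-\delta}).\]
\end{theorem}

OpenAI has announced a proof of the relevant form of Vojta's conjecture, which \cite[\S1.6]{BS} reports as still under examination. Granting it, our statements on torsion also follow from \cite{JOP,BS}, and it gives another route to the tail estimates below. Our arguments are independent of it. As far as we know, the counts for $N=3$ and $N\ge5$ have not appeared before, even conditionally.

The main point is to count points of enormous height rather than to exclude them. If the exponents in the relevant factorization are spread out, then a small set of primes determines the point by a gap principle. If they are nearly commensurable, then products of several points violate a bound for linear forms in two logarithms. Triples of polynomial height are handled by the lattice and Fourier bounds of Browning, Lichtman and Ter\"av\"ainen~\cite{BLT} and Bernert~\cite{Ber}.

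\subsection*{Notation}
Estimates containing $\eps$ are asserted for each $\eps>0$, with constants depending on $\eps$. The positive constants $\delta$ (small) and $A$ (large) may change from line to line. By $x\sim Y$ we mean $Y\le x<2Y$, and $\|t\|$ is the distance from $t$ to $\ZZ$. The powerful part of an integer is the product of its exact prime power divisors $p^e$ with $e\ge2$. On a number field $k$, the absolute value $|\cdot|_v$ extends a standard one on $\QQ$, we put $n_v=[k_v:\QQ_v]/[k:\QQ]$, and $h$ is the absolute logarithmic height.

We freely use the divisor bound, and the fact that for fixed $K$ only $O(R^\eps)$ integers up to $R^K$ have a given radical. The Faltings height of $E/\QQ$ is $O(\cond(E)\log\cond(E))$ by Murty and Pasten~\cite{MP}. We only need the consequence
\begin{equation}\label{eq:MP}
h(j(E))\ll\cond(E)^2.
\end{equation}
Applied to Frey curves, it gives $\log c\ll\rad(abc)^2$ for every triple.

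\section{A reduction to local profiles}

Fix $C\ge1$, let $R$ be large and put $L=\log R$. In this section and the next, $F$ is an integral binary form of degree $3\le n\le 6$ with nonzero discriminant and coefficients bounded by $R^C$, and $\Sigma$ is a set of primes with product at most $R^C$. Constants may depend on $C$, which we enlarge when needed, but never on $F$ or $\Sigma$.

We represent $x\in\PP^1(\QQ)$ by a pair of coprime integers, always with $F(x)\ne0$, and put
\[H=e^{h(x)},\qquad e_p=v_p(F(x)),\qquad \Phi=\prod_{p\notin\Sigma}p^{e_p}.\]
We call $x$ \emph{$K$-large} if $KL\le h(x)\le R^C$.

Let $k$ be the splitting field of $F$. Its degree is bounded and it ramifies only at divisors of the discriminant of $F$, so its discriminant $\Delta_k$ is at most $R^{O(1)}$ in size. Write $aF=\ell_1\cdots\ell_n$ with $0\neq a\in\ZZ$ and linear forms $\ell_i$ over $\mathcal O_k$, where $a$ and all conjugates of the coefficients are at most $R^{O(1)}$. Let $\wedge$ denote the $2\times2$ determinant, and let $\mathfrak d$ be the product of $a\Delta_k$ and the norms of all $\ell_i\wedge\ell_j$ with $i\ne j$.

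The hypotheses of Propositions~\ref{prop:gap} and~\ref{prop:power} below persist when $\Sigma$ is enlarged. In proving them, we may therefore assume that $\Sigma$ contains the primes dividing $\mathfrak d$. Let $S$ be the set of places above $\Sigma\cup\{\infty\}$, and put
\[\mu_{i,v}(x)=\log\big(|x|_v/|\ell_i(x)|_v\big),\]
where $|x|_v$ is the maximum norm. Then $\sum_vn_v\mu_{i,v}(x)=h(x)$. If $v\notin S$ lies above $p$, then one of the $\mu_{i,v}(x)$ equals $e_p\log p$ and the others vanish. Hence
\begin{equation}\label{eq:total}
\sum_i\sum_{v\in S}n_v\mu_{i,v}(x)=nh(x)-\log\Phi.
\end{equation}
For $v\in S$, let $c_v$ be a large constant multiple of $-\log|\mathfrak d|_v$ if $v$ is finite, and of $L$ if $v$ is infinite. Then $\sum n_vc_v\ll L$. The identity $(\ell_i\wedge\ell_j)(x\wedge x')=\ell_i(x)\ell_j(x')-\ell_j(x)\ell_i(x')$ shows that, for $i\ne j$,
\begin{gather}
\mu_{i,v}(x)\ge-c_v,\qquad \min(\mu_{i,v}(x),\mu_{j,v}(x))\le c_v,\label{eq:one}\\
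|x\wedge x'|_v\le|x|_v|x'|_v\exp\big(c_v-\min(\mu_{i,v}(x),\mu_{i,v}(x'))\big).\label{eq:wedge}
\end{gather}
We now sort the points into approximation classes, in the manner of Mahler and Evertse~\cite{Ev}.

\begin{lemma}\label{lem:profile}
Let $0<\gamma<1$. The $1$-large points can be divided into $O_\gamma(R^\eps)$ classes, each with numbers $h_0$ and $\delta_v\geq 0$ such that $\sum_{v\in S}n_v\delta_v\le\gamma h_0$ and
\[h_0\le h(x)\le(1+\gamma)h_0,\qquad|\mu_{i,v}(x)-\mu_{i,v}(x')|\le\delta_v\]
for all $x,x'$ in the class, all $i$ and all $v\in S$.
\end{lemma}
\begin{proof}
Take for $h_0$ a power of $1+\gamma$, which gives $O_\gamma(L)$ choices. Put $L_v=\log p$ for $v\mid p$ and $L_v=L$ for $v\mid\infty$, so that $\sum_{v\in S}n_vL_v\le AL$. Let $\delta_v=\gamma h_0L_v/(AL)$, and sort the points by the integers $f_{i,v}=\lfloor\mu_{i,v}(x)/\delta_v\rfloor$.

By \eqref{eq:one} we have $\sum_v n_v|\mu_{i,v}(x)|\ll h_0$, so $\sum|f_{i,v}|L_v\ll_\gamma L$. For any $t>0$, Rankin's trick bounds the number of such vectors by
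\[R^{O_\gamma(t)}\prod_{i,v}\sum_{f\in\ZZ}e^{-t|f|L_v}\le R^{O_\gamma(t)}O_t(1)^{|S|}.\]
This suffices, since $|S|\ll L/\log L$.
\end{proof}

\section{Two bounds at large height}

The first bound is the classical gap principle.

\begin{prop}\label{prop:gap}
For $0<\eta<1$ there is $K$ such that $O_\eta(R^\eps)$ of the $K$-large points satisfy $\Phi\le H^{n-2-\eta}$.
\end{prop}
\begin{proof}
Take $\gamma=\eta/4$, and suppose that one class contains two such points $x\ne x'$. For each $v\in S$, choose $i$ with $\mu_{i,v}(x)$ maximal. By \eqref{eq:total} and \eqref{eq:one}, the sum of these maxima with weights $n_v$ is at least $(2+\eta)h_0-O(L)$. The product formula for $x\wedge x'$ and \eqref{eq:wedge} give
\[0\le h(x)+h(x')-(2+\eta)h_0+\gamma h_0+O(L)\le-\eta h_0/4+O(L),\]
which is false for large $K$.
\end{proof}

The second bound needs an estimate for two logarithms of numbers close to $1$. Estimates of this type are known at one archimedean place or to an integer modulus; see Bugeaud~\cite{Bug}. We prove a version for several places by the Thue--Siegel method.

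\begin{lemma}\label{lem:pade}
Let $r,J,D$ be positive integers with $4r\le D$, and let $\lambda_v\ge0$ be almost all zero. Suppose that $\xi,u\in k^\times$, that $\xi\ne1$, and that
\[|\xi-1|_v\le e^{-\lambda_v/(rJ)},\qquad|u\xi^{-D}-1|_v\le e^{-\lambda_v}\]
whenever $\lambda_v>0$. Then $\sum n_v\lambda_v\le4rh(\xi)+Jh(u)+O(JD)$.
\end{lemma}
\begin{proof}
By Siegel's lemma, there are integers $p_{ij}$ of size $e^{O(JD)}$, not all zero, such that
\[f=\sum_{0\le j<J}\phi_j,\qquad\phi_j(T)=\sum_{0\le i<4r}p_{ij}T^{i+jD},\]
vanishes to order at least $3rJ$ at $T=1$. Put $\zeta=u\xi^{-D}$ and $g=\sum_j\zeta^j\phi_j$.

We claim that $g$ vanishes to order less than $2rJ$ at $\xi$. The nonzero $\phi_j$ have distinct degrees, so their Wronskian is nonzero. It is a power of $T$ times a polynomial of degree at most $J(4r-1)$. It vanishes to order at least $3rJ-J+1$ at $1$, and if the claim fails, to order at least $2rJ-J+1$ at $\xi$. These orders add up to more than $J(4r-1)$, which proves the claim.

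Hence, for some $\nu<2rJ$,
\[0\ne\Delta=\xi^\nu\frac{g^{(\nu)}(\xi)}{\nu!}=\sum_{i,j}p_{ij}\binom{i+jD}{\nu}\xi^iu^j.\]
Up to a factor $e^{O(JD)}$ at the infinite places, we have $|\Delta|_v\le\max(1,|\xi|_v)^{4r}\max(1,|u|_v)^J$ for all $v$. If $\lambda_v>0$, write instead
\[\Delta=\xi^\nu\frac{f^{(\nu)}(\xi)}{\nu!}+\sum_{i,j}p_{ij}\binom{i+jD}{\nu}\xi^{i+jD}(\zeta^j-1).\]
The Taylor expansion of $f^{(\nu)}/\nu!$ at $1$ has integer coefficients of size $e^{O(JD)}$ and begins in degree greater than $rJ$. Thus $|\Delta|_v\le e^{-\lambda_v}$, with the same proviso at infinity. The product formula finishes the proof.
\end{proof}

\begin{prop}\label{prop:power}
For every $\eps>0$ there is $\kappa>0$ with the following property. For each $\eta>0$ there is $K$ such that $O_{\eps,\eta}(R^\eps)$ of the $K$-large points satisfy $\Phi\le H^{n-1/2}$ and
\begin{equation}\label{eq:comm}
\sum_{p\notin\Sigma}\|e_p/D_0\|\log p\le\kappa L
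\end{equation}
for some real $D_0$ with $\eta\le D_0L/h(x)\le4$.
\end{prop}
\begin{proof}
We may take $\kappa,\eta\le1/100$. Apply Lemma~\ref{lem:profile} with $\gamma=\kappa\eta$, and put $E=h_0/L$. Round $D_0$ up to an integer $D$ of the form $\lceil(1+\kappa\eta/12)^i\rceil$. For large $K$ we have $D\le(1+\kappa\eta/6)D_0$. Since $\log\Phi\le6h(x)$, the bound \eqref{eq:comm} then holds for $D$ with $2\kappa$ in place of $\kappa$. There are $O_{\kappa,\eta}(L)$ values of $D$, so it suffices to bound the set $\cX$ of our points in one class and with one value of $D$. Note that $\eta E\le D\le10E$.

By \eqref{eq:total}, we may number the $\ell_i$ so that $\sum_{v\in S}n_v\mu_{3,v}(x)\ge h_0/12$ for one $x\in\cX$. Put
\[z(x)=\frac{(\ell_2\wedge\ell_3)\,\ell_1(x)}{(\ell_1\wedge\ell_3)\,\ell_2(x)},\qquad\text{so that}\qquad z(x)-1=-\frac{(\ell_1\wedge\ell_2)\,\ell_3(x)}{(\ell_1\wedge\ell_3)\,\ell_2(x)}.\]
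Let $\lambda_v=\max(0,\min_{x\in\cX}\mu_{3,v}(x)-3c_v)$ for $v\in S$, and $\lambda_v=0$ otherwise. For large $K$ we have
\begin{equation}\label{eq:Lambda}
h_0/20\le\sum n_v\lambda_v\le2h_0.
\end{equation}
If $\lambda_v>0$, then \eqref{eq:one} gives $|z(x)-1|_v\le e^{-\lambda_v-c_v}$ for all $x\in\cX$. Let $s$ be a fixed positive integer, to be chosen in terms of $\eps$. As $c_v\ge L$ at infinity, each quotient
\[Z=\prod_{i=1}^s\frac{z(x_i)}{z(x_i')}\qquad(x_i,x_i'\in\cX)\]
satisfies $|Z^{\pm1}-1|_v\le e^{-\lambda_v}$ whenever $\lambda_v>0$.

For a prime ideal $\fp\notin S$ above $p$, we have $v_\fp(z(x))\in\{0,\pm e_p\}$. Define the fractional ideal
\[\fa(x)=\prod_{\fp\notin S}\fp^{[v_\fp(z(x))/D]},\]
where $[\cdot]$ denotes a nearest integer. Suppose that $\xi$ generates $\prod_i\fa(x_i)\fa(x_i')^{-1}$ and that $\big|\log|\xi|_v\big|\le1$ for all $v\mid\infty$. Put $u=\xi^D/Z$. Since $|[t]|\le2|t|$, we have the first of the estimates
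\begin{equation}\label{eq:heights}
h(\xi)\ll sh_0/D,\qquad h(u)\ll s\kappa DL+D.
\end{equation}
For the second, we bound $\sum n_v\big|\log|u|_v\big|$. The places outside $S$ contribute at most $4s\kappa DL$ by \eqref{eq:comm}. Those in $S$ contribute at most $2s\gamma h_0+D$, and $\gamma h_0\le\kappa DL$.

It follows that $x\mapsto\fa(x)$ is injective on $\cX$. Indeed, if $\fa(x)=\fa(x')$, then \eqref{eq:heights} with $s=1$ and $\xi=1$ gives $h(Z)\ll(\kappa+1/L)h_0$. But if $Z\ne1$, then Liouville's inequality gives $\sum n_v\lambda_v\le h(Z)+\log2$, contrary to \eqref{eq:Lambda} for small $\kappa$.

We claim that there are only $O_{s,\eta}(R^A)$ distinct products $\fa=\fa(x_1)\cdots\fa(x_s)$, where $A$ depends only on $C$. By Minkowski's theorem, each $\fa$ contains some $y\ne0$ with
\[|y|_v\le(|\Delta_k|^{1/2}\,\mathrm{N}\fa)^{1/[k:\QQ]}\qquad(v\mid\infty).\]
The integral ideal $y\fa^{-1}$ has norm at most $|\Delta_k|^{1/2}$, and $\big|\log|y|_v\big|\ll_{s,\eta}L$ for $v\mid\infty$. Attach to $\fa$ the following data:
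\begin{itemize}
\item the ideal $y\fa^{-1}$, which fixes $|y|_v$ for all finite $v\in S$;
\item for finite $v$ with $\lambda_v>0$, the coset of $y$ modulo $\{t:|t-1|_v\le e^{-\lambda_v/E}\}$;
\item for infinite $v$, a complex logarithm of $y$ to within $e^{-\lambda_v/E}/10$.
\end{itemize}
Since $\sum n_v\lambda_v/E\le2L$, the data take $O_{s,\eta}(R^A)$ values. If two distinct products have the same data, then $\xi=y/y'\ne1$ satisfies \eqref{eq:heights}, and $|\xi-1|_v\le e^{-\lambda_v/E}$ whenever $\lambda_v>0$. Apply Lemma~\ref{lem:pade} with $r=\lfloor\sqrt\kappa D\rfloor$ and $J=\lceil E/r\rceil$. For large $K$ we have $r\ge1$ and $J\ll E/(\sqrt\kappa D)$, so that
\[h_0\ll s\sqrt\kappa\,h_0+h_0/(\sqrt\kappa L).\]
This is false if $\kappa$ is small in terms of $s$ and $R$ is large. The claim follows.

Finally, the numerator and denominator of $\fa(x)$ have norm $R^{O(1/\eta)}$, and so have $O_\eta(L/\log L)$ prime factors. Colouring the prime ideals randomly with two colours, we find $\cX'\subset\cX$ with $|\cX'|\gg|\cX|R^{-\eps}$ such that no prime ideal occurs both in a numerator and in a denominator. By the divisor bound, each product arises from $O(R)$ tuples in $\cX'$. Hence $|\cX'|^s\ll R^{A+1}$. We take $s=\lceil(A+1)/\eps\rceil$ and rescale $\eps$.
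\end{proof}

Given $0<\sigma<1$, we call a prime \emph{small} if it is at most $R^\sigma$, and \emph{big} otherwise. The use of Dirichlet's theorem below to pass from many logarithms to two is as in Bilu and Bugeaud~\cite{BB}.

\begin{cor}\label{cor:large}
Let $\eps>0$ and $1\le B\le R^C$. Consider the $K$-large points with $\rad\Phi\le B$, where $K$ is sufficiently large, independently of $B$.
\begin{enumerate}
\item[(a)] Given $\sigma$, there is $\eta>0$ such that $O(R^\eps)$ of them have $\Phi\le H^{n-1/2}$ with the small primes contributing at most $H^\eta$ to $\Phi$.
\item[(b)] $O(R^\eps)$ of them have $\Phi\le R^CH^{n-2}$.
\item[(c)] $O(B^{1/2}R^\eps)$ of them have $\Phi\le R^CH^{n-1}$.
\end{enumerate}
\end{cor}
\begin{proof}
(a) Take $\kappa$ from Proposition~\ref{prop:power}. At most $C/\sigma$ big primes divide $\Phi$. By Dirichlet's theorem, there is a positive integer $\nu\le\nu_0(\kappa,\sigma)$ with $\|\nu e_pL/h(x)\|\le\kappa/(2C)$ for all of them. Then \eqref{eq:comm} holds with $D_0=h(x)/(\nu L)$ if $\eta=\kappa/(2\nu_0)$.

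(b) Take $\sigma=\eps/3$. By (a), we may assume that the small primes contribute more than $H^\eta$ to $\Phi$. List them by decreasing $e_p$, and take the shortest initial segment with product at least $R^\sigma$, or the whole list if there is none. There are at most $R^{2\sigma}$ possibilities for this set, and it contributes at least $H^{\eta\sigma/C}$ to $\Phi$. Adjoin it to $\Sigma$ and apply Proposition~\ref{prop:gap}.

(c) Take $\sigma=\eps/3$. If the small primes dividing $\Phi$ have product at most $B^{1/2}$, adjoin them to $\Sigma$ and apply (a). Otherwise the big primes have product at most $B^{1/2}$. Adding small primes to them one at a time, we split the primes of $\Phi$ into two sets, each with product at most $B^{1/2}R^\sigma$. Adjoin to $\Sigma$ the set that contributes more to $\Phi$. Since $(n-1)/2\le n-2$, part (b) applies.
\end{proof}

\section{Triples and split forms}

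\begin{prop}\label{prop:tail}
There is $\delta>0$ such that, for $1\le M\le R$, there are $O(R^{2/3+\eps}M^{-\delta})$ triples with $\rad(abc)\le R$ for which the powerful part $m$ of $abc$ is at least $M$.
\end{prop}
\begin{proof}
\emph{Large height.} Let $F(U,V)=UV(U+V)$ and $x=(a:b)$. By \eqref{eq:MP}, we have $h(x)\le R^3$. Take $\kappa$ from Proposition~\ref{prop:power} with $\eps=1/10$, and put $\sigma=\min(10^{-3},\kappa/50)$. We show that $O(R^{2/3-\sigma/2})$ triples are $K$-large, for a suitable absolute $K$.

For a set $\cU$ of primes dividing $abc$, define its cost and its weight by
\[\rho(\cU)=\frac1L\sum_{p\in\cU}\log p,\qquad w(\cU)=\frac1{h(x)}\sum_{p\in\cU}e_p\log p.\]
The total cost is at most $1$, and the total weight is at most $3+\sigma$. There are at most $R^\theta$ sets $\Sigma$ of cost at most $\theta$. By Proposition~\ref{prop:gap}, we may therefore assume:
\begin{equation}\label{eq:star}
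\text{the complement of any set of cost at most $2/3-\sigma$ has weight greater than $1-\sigma$.}
\end{equation}

Suppose first that the small primes have cost at most $2/3-\sigma$. If the big primes have weight at most $5/2$, we apply Corollary~\ref{cor:large}(a) with $\Sigma$ the set of small primes dividing $abc$. Otherwise the small primes have weight less than $1/2+\sigma$, so the big primes have cost greater than $3/5$ by \eqref{eq:star}. In that case, we add to $\Sigma$ the primes of whichever of $a,b,c$ has the cheapest set of big primes. Then $\rho(\Sigma)\le1-\frac23\cdot\frac35=\frac35$ and $\Phi\le2H^2$, so Corollary~\ref{cor:large}(a) applies again.

Now suppose that the small primes have cost greater than $2/3-\sigma$, and list them by decreasing $e_p$. Let $\cU_+$ and $\cU_-$ be the shortest initial and final segments of cost at least $1/3-2\sigma$. Their costs $\rho_\pm$ are at most $1/3-\sigma$, so they are disjoint. By \eqref{eq:star}, their weights satisfy $w_++w_-<2+2\sigma$.

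Let $\cU'$ be the shortest final segment of $\cU_+$ of cost at least $3\sigma$. Then $w(\cU')\le4\sigma w_+/\rho_+\le40\sigma$. The complement of $\cU_-\cup\cU'$ has cost at most $2/3-\sigma$, so \eqref{eq:star} gives $w_->1-41\sigma$. Hence $w_+<1+43\sigma$.

Let $D_0$ be the least exponent occurring in $\cU_+$, and put $\tau=D_0L/h(x)$. Then $w_-/\rho_-\le\tau\le w_+/\rho_+$, so that $2\le\tau\le4$. Moreover,
\[\frac1L\sum_{p\in\cU_+\cup\cU_-}\Big|\frac{e_p}{D_0}-1\Big|\log p=\frac{w_+-w_-}\tau-(\rho_+-\rho_-)\le43\sigma\le\kappa.\]
Thus Proposition~\ref{prop:power} applies with $\Sigma$ the complement of $\cU_+\cup\cU_-$, which has cost at most $1/2$. These triples number $O(R^{3/5})$.

\emph{Polynomial height.} We may now assume that $c\le R^K$ for a fixed integer $K$. Suppose first that $\rad m\le R^{3/5}$. Fixing $m$ and its distribution among $a,b,c$ confines $(a,b)$ to a lattice of index $m$. A symmetric box of area $V$ contains $O(V/m+1)$ primitive points of this lattice, and $ab\le(abc)^{2/3}\le(Rm/\rad m)^{2/3}$. Summing over dyadic boxes and over powerful $m$, we obtain
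\begin{equation}\label{eq:msum}
\ll R^{2/3+\eps}\sum_{m\ge M}m^{-1/3}(\rad m)^{-2/3}+R^{3/5+\eps}\ll R^{2/3+\eps}M^{-1/7}+R^{3/5+\eps}
\end{equation}
triples, by Rankin's trick.

Finally, suppose that $\rad m>R^{3/5}$. The primes with $e_p>30K$ have product at most $R^{1/10}$. So for some $2\le j\le30K$, one of $a,b,c$ equals $uy^j$, where $y$ is squarefree, coprime to $u$, and at least $R^{1/(180K)}$. After a dyadic decomposition, we have $y\sim Y$, while $u$ and the two other terms lie in sets $\mathcal A_1,\mathcal A_2,\mathcal A_3$ with $Y\prod|\mathcal A_i|\ll R^{1+\eps}$.

We use the argument of \cite[Prop.~3]{Ber}, which builds on \cite[Prop.~3.1]{BLT}. Let $S_1(\alpha)=\sum_{u,y}e^{2\pi i\alpha uy^j}$, and let $S_2,S_3$ be the exponential sums over $\mathcal A_2,\mathcal A_3$. The divisor bound gives $\|S_1\|_2^2\ll|\mathcal A_1|YR^\eps$. By Cauchy's inequality in $u$, the moment $\|S_1\|_4^4$ is at most $|\mathcal A_1|$ times the number of solutions of
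\[u(y^j-y'^j)=u_1y_1^j-u_2y_2^j.\]
This number is $O(|\mathcal A_1|^2Y^2R^\eps)$: a nonzero right side leaves $O(R^\eps)$ choices on the left because $j\geq2$, and the case where both sides vanish is covered by the second moment. Hence $\|S_1\|_3^3\ll|\mathcal A_1|^2Y^{3/2}R^\eps$. Also $\|S_i\|_3^3\le|\mathcal A_i|^2$ for $i=2,3$. By H\"older's inequality, there are $\ll\prod\|S_i\|_3\ll R^{2/3+\eps}Y^{-1/6}$ such triples.
\end{proof}

\begin{prop}\label{prop:split}
Let $F$ be a fixed product of $n\ge3$ pairwise non-proportional integral linear forms. Let $w:\ZZ^2\to[-1,1]$ be periodic modulo $q_0$. Summing over coprime $(a,b)$ with $F(a,b)\ne0$, we have
\[\sum_{\rad F(a,b)\le R}w(a,b)=c(w)R^{2/n}+O(q_0^AR^{2/n-\delta}).\]
Here $c(1)=\omega\prod_p\int p^{(2/n)\max(v_p(F)-1,0)}>0$, where $\omega$ is the area of $\{|F|\le1\}$ and the integral is over the primitive vectors in $\ZZ_p^2$.
\end{prop}
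\begin{proof}
Let $m$ be the powerful part of $F(a,b)$. We first show that, for $1\le M\le R$, there are $O(R^{2/n+\eps}M^{-\delta})$ pairs with $m\ge M$. Any three factors of $F$ satisfy a linear relation. They therefore give a triple, which determines $(a,b)$ up to $O(1)$ choices. Up to bounded factors, its radical and powerful part are the products of those of the three values.

Put $Z=M^\gamma$ with $\gamma>0$ small. The pairs for which one of these triples has radical at most $R^{3/n}/Z$ number $O(R^{2/n+\eps}Z^{-2/3})$, by Proposition~\ref{prop:tail}. For the other pairs, all these radicals are $O(R^{3/n}Z^{n^3})$, since their geometric mean is $O(R^{3/n})$. One of the triples has powerful part $\gg M^{1/n}$, and Proposition~\ref{prop:tail} suffices again if $\gamma$ is small enough.

Next, let $q$ be divisible by the product $P_0$ of the primes dividing the discriminant of $F$. Consider the pairs in a given class modulo $q$ with $0<|F|\le T$ and $p^2\nmid F$ for all $p\nmid q$. We claim that, uniformly in $q$, their number is
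\begin{equation}\label{eq:sieve}
\omega q^{-2}\prod_{p\nmid q}\beta_p\cdot T^{2/n}+O(T^{2/n-\delta}),
\end{equation}
where $\beta_p$ is the density of the condition $p^2\nmid F$.

Put $Z=T^{1/n+\gamma}$ and $y=T^{1/(4n)}$. The region $\max(|a|,|b|)>Z$ contributes $O(T/Z^{n-2})$ to both the count and the area. In the remaining box, we apply M\"obius inversion to the condition $e^2\mid F$ with $(e,q)=1$. For squarefree $e$ this condition defines $O(e^{2+\eps})$ classes modulo $e^2$. So the $e\le y$ give the main term, with an error $O(y^{3+\eps}Z+Z^2y^{-1+\eps})$. If $e>y$, then some divisor $e'>y^{1/(n+1)}$ of $e$ either divides $\gcd(a,b)$ or has its square dividing one linear factor. These terms contribute $O(T^\eps Z^2y^{-1/(n+1)})$. This proves \eqref{eq:sieve} for small $\gamma$.

For each powerful $m<M$, we apply \eqref{eq:sieve} with $q=(q_0mP_0)^2$ and $T=Rm/\rad m$, and sum over the relevant classes. The total error is $O((q_0M)^AR^{2/n-\delta})$. The coprime pairs with powerful part $m$ have density $O(m^{-1+\eps})$. Hence the series of main terms converges, with a tail $O(M^{-\delta})$, as in \eqref{eq:msum}. We take $M$ to be a small power of $R$. For $w=1$, the series factors as stated.
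\end{proof}

\section{Two further equations}

\begin{prop}\label{prop:two}
Let $F_1,F_2$ be integral binary forms of the same degree $d\in\{2,3\}$, with coefficients bounded by $R^C$, such that $F_1F_2$ has nonzero discriminant. For $B\le R^C$, there are $O(B^{1/2}R^\eps)$ points $x\in\PP^1(\QQ)$ with $h(x)\le R^C$, $F_1(x)F_2(x)\ne0$ and $\rad F_1(x)\rad F_2(x)\le B$.
\end{prop}
\begin{proof}
By symmetry, we may assume that $\rad F_1(x)\le B^{1/2}$, and we fix this radical. Let $\Sigma$ be its set of primes. Corollary~\ref{cor:large}(b) for $F_1F_2$ shows that $O(R^\eps)$ points are $K$-large.

For the other points, $F_1(x)$ takes $O(R^\eps)$ values, and each is taken $O(R^\eps)$ times. For reducible $F_1$, this follows from the divisor bound. For irreducible quadratic $F_1$, there are $O(R^\eps)$ ideals of a given norm, each with $O(L)$ generators of size $R^{O(1)}$. For irreducible cubic $F_1$, Bombieri and Schmidt~\cite{BSch} show that $F_1(x)=t$ has $O(3^{\nu})$ primitive solutions, where $\nu$ is the number of primes dividing $t$.
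\end{proof}

\begin{prop}\label{prop:linear}
Fix $d\in\{2,3\}$ and nonzero integers $g_0,g_1$, and let $m$ be an integer with $0<|m|\le R^C$. There are $O(R^{3/4+\eps})$ pairs of coprime nonzero integers $b,c$ with $\rad(bc)\le R$ and $\log|bc|\le R^C$ such that
\[g_0b+g_1c=ma^d\qquad\text{for some }a\in\ZZ.\]
\end{prop}
\begin{proof}
By symmetry, we may assume that $\rad c\sim\Gamma$ and $\rad b\sim B$, where $\Gamma\le B$ and $\Gamma B\le R$. Note that $\Gamma B^{1/2}\le R^{3/4}$.

Write $c=c_0y^d$ with $c_0$ free of $d$-th powers. There are $O(\Gamma R^\eps)$ choices for $c_0$ and $\rad c$. Put
\[F(U,V)=V(mU^d-g_1c_0V^d),\qquad x=(a:y),\]
and let $\Sigma$ be the set of primes dividing $g_0c$. Then $\Phi\mid b$ and $\Phi\le R^{O(1)}H^d$. The point $x$ determines $b/c$, and $h(b/c)\le dh(x)+O(L)$. By Corollary~\ref{cor:large}(c), there are $O(\Gamma B^{1/2}R^\eps)$ pairs with $\max(|b|,|c|)>R^K$, for a suitable $K$. From now on, $|b|,|c|\le R^K$.

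If $(b,c)$ and $(b,c')$ are distinct solutions, then $m(a^d-a'^d)=g_1(c-c')$. So $c$ and $c'$ determine $b$ up to $O(R^\eps)$ choices. By Cauchy's inequality, the number $T$ of solutions satisfies $T^2\ll R^\eps B(T+\Gamma^2)$, whence $T\ll R^\eps(B+\Gamma B^{1/2})$. This suffices unless $B>R^{3/4}$, which we now assume.

Suppose that all primes dividing $b$ are at most $R^{1/2}$. Then $b=b_1b_2$ with coprime factors whose radicals are both at least $R^{1/4}$, and we may take $|b_1|\ge|b_2|$. There are $O(R^{3/4+\eps})$ choices for $(b_1,c)$. Since $b_1$ is coprime to $c$, the congruence $ma^d\equiv g_1c \pmod{b_1}$ has $O(R^\eps)$ solutions. The inequality $|ma^d-g_1c|\ll b_1^2$ confines $a$ to $d$ intervals of length $O(|b_1|)$. Hence there are $O(R^\eps)$ choices for $a$.

In the remaining case, $b=b_1p^j$ with $p\nmid b_1$, where $p\sim P\ge R^{1/2}$ and $j\le2K$. There are $O(R^{1+\eps}/P)$ choices for $(b_1,c,j)$. Let $q$ be a prime not dividing $6jmg_0g_1b_1c$. By Weil's bound, $p$ lies in at most $\nu(q)=q/\gcd(d,q-1)+O(\sqrt q)$ classes modulo $q$. For both values of $d$, we have
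\[\sum_{q\le Q}\frac{\log q}{\nu(q)}\ge2\log Q-O(\log L).\]
Gallagher's larger sieve~\cite{Gal} bounds the number of $p$ by $O(Q)$ as soon as this sum exceeds $\log P+1$. We take $Q=P^{1/2}R^\eps$ and obtain $O(R^{1+\eps}P^{-1/2})=O(R^{3/4+\eps})$ solutions.
\end{proof}

\section{The final count}

\begin{proof}[Proof of Theorem~\ref{thm:abc}]
Apply Proposition~\ref{prop:split} to $F=UV(U+V)$. There are six times as many pairs as triples, and $\omega=3\Gamma(1/3)^2/\Gamma(2/3)$. The primitive vectors with $v_p(F)=e$ have measure $(1-1/p)(1-2/p)$ if $e=0$, and $3(1-1/p)^2p^{-e}$ if $e\ge1$. Summing the geometric series gives the stated constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
We use the following observation twice. Suppose that
\begin{equation}\label{eq:limit}
S(X)=c_YX^\theta+O(Y^AX^{\theta-\delta}+X^{\theta+\eps}Y^{-\delta})\qquad(1\le Y\le X).
\end{equation}
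Taking $X$ to be a large power of $Y$ shows that $c_{Y'}-c_Y\ll Y^{-\delta/2}$ for $Y'\sim Y$. Hence $c_Y$ tends to a limit $c$, and $S(X)=cX^\theta+O(X^{\theta-\delta'})$ for some $\delta'>0$.

For $N=4,6,8,12$, the curve $X_0(N)\cong\PP^1$ has no elliptic points, and it has $n=3,4,4,6$ cusps, all rational. Let $F$ be the product of the corresponding linear forms. All zeros of $j$ are triple and all zeros of $j-1728$ are double. So there are integral forms $f,g$, coprime to $F$, such that $j=6912f^3/(4f^3+27g^2)$ and the denominator has the same zeros as $F$. The pairs $(E,G)$ are then given by
\[y^2=x^3+d^2f(a,b)x+d^3g(a,b),\]
with $(a,b)$ coprime, $F(a,b)\ne0$ and $d$ a squarefree integer. Each pair arises exactly twice.

For all primes outside a finite set $\mathcal P$, the conductor exponent is $2$ if $p\mid d$, it is $1$ if $p\nmid d$ and $p\mid F(a,b)$, and it is $0$ otherwise. For $p\in\mathcal P$, it is a locally constant function on the compact set of primitive $(a,b)\in\ZZ_p^2$ and $d\in\ZZ_p$ with $v_p(d)\le1$. Away from $F=0$, this follows from Tate's algorithm. Near $F=0$, the curve is the twist of a Tate curve by the square class of $6dg(a,b)$, which is locally constant.

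Put $r=\rad F(a,b)$, let $r'$ be its part coprime to $\mathcal P$, and write $d=d_1d_2$ with $d_1=\gcd(d,r')$. It follows that
\begin{equation}\label{eq:cond}
\cond(E)=\psi(a,b,d)\,rd_1d_2^2,
\end{equation}
where $\psi>0$ is periodic to a fixed modulus composed of the primes in $\mathcal P$.

Let $N=4$. For given $(a,b)$, there are $O(r^\eps(X/r)^{1/2})$ admissible $d$, and $|d|>Y$ forces $r\ll X/Y$. By Proposition~\ref{prop:split}, the terms with $|d|>Y$ contribute $O(X^{2/3+\eps}Y^{-1/6})$. For fixed $|d|\le Y$, the ratio $\cond(E)/r$ is periodic in $(a,b)$ to a modulus $O(Y)$. So Proposition~\ref{prop:split} gives \eqref{eq:limit} with $\theta=2/3$. The limit is positive, since $c_Y\ge c_1>0$.

Passing from $E$ to $E/2G$ identifies the pairs $(E,G)$ with curves carrying an ordered basis of rational $2$-torsion points, and it preserves the conductor. This gives the statement on full $2$-torsion.

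For the other $N$, we sum over $d$ first. The number of squarefree $d_2$ with $|d_2|\le Y$, coprime to $r'$ and in a given class to our fixed modulus, is
\[cY\prod_{p\mid r'}(1+p^{-1})^{-1}+O\Big(Y^{1/2}\prod_{p\mid r'}(1-p^{-1/2})^{-1}\Big)\]
for all $Y>0$. Here $c$ is unchanged when the class is multiplied by a unit. Summing over $d_1\mid r'$ in \eqref{eq:cond}, we find $W(X/r)^{1/2}+O(W^*(X/r)^{1/4})$ admissible $d$, where
\[W=w_0(a,b)\prod_{p\mid r'}\frac{1+p^{-1/2}}{1+p^{-1}},\qquad W^*=\prod_{p\mid r'}\frac{1+p^{-1/4}}{1-p^{-1/2}},\]
and $w_0>0$ is periodic.

Both products have the form $\sum_{e\mid r}\phi(e)$ with $\phi(e)\ll e^{-1/5}$. Truncating at $e\le Y$ and applying Proposition~\ref{prop:split} leads to \eqref{eq:limit} for the sums of $W$ and $W^*$ over $r\le R$. Hence
\[\sum_{r\le R}W=cR^{2/n}+O(R^{2/n-\delta}),\qquad\sum_{r\le R}W^*\ll R^{2/n},\]
and $c>0$ because $W\gg1$. Partial summation over $r\ll X$, with $n=4$ or $n=6$, completes the proof.
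\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For the lower bound, take $y^2=x(x^2+ax-b)$ with coprime positive integers $a\le\delta X^{1/4}$ and $b\le\delta X^{1/2}$. The conductor is $O(b(a^2+4b))$, and $a^2/b$ is an invariant of the curve with its point $(0,0)$.

For the upper bounds, note that a prime $p\ge5$ of bad reduction with $v_p(j)\ge0$ satisfies $p^2\mid\cond(E)$. Also, $j$ and the set of bad primes determine $E$ up to $O(X^\eps)$ twists. So each fixed $j$ contributes $O(X^{1/2+\eps})$, and we may assume that $j\ne0,1728$.

By Mazur~\cite{Maz}, only finitely many $j$ occur for isogenies of prime degree outside $\{2,3,5,7,13\}$. Every $N\ge5$ is divisible by $6$, $8$, $9$ or a prime at least $5$. In view of Theorem~\ref{thm:asymp}, it remains to treat $N=2,3,5,7,9,13$. In each case $E$ gives a point $t=b/c$ of $X_0(N)\cong\PP^1$, with $b,c$ coprime, and $h(t)\ll X^2$ by \eqref{eq:MP}.

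For $N=9$, there are two rational and two conjugate cusps, which define quadratic forms $F_1$ and $F_2$. Let $s$ be the product of the bad primes $p\ge5$ with $v_p(j)\ge0$. Then $\rad F_1(b,c)\rad F_2(b,c)\ll X/s^2$. Proposition~\ref{prop:two} gives
\[I_9(X)\ll X^\eps\sum_{s\le\sqrt X}(X/s^2)^{1/2}\ll X^{1/2+2\eps}.\]

For the prime degrees, we use the classical parametrizations
\begin{align*}
N&=2:&t(j-1728)&=(t+64)(t-8)^2,\\
N&=3:&tj&=(t+27)(t+3)^3,\\
N&=5:&t(j-1728)&=(t^2+22t+125)(t^2+4t-1)^2,\\
N&=7:&tj&=(t^2+13t+49)(t^2+5t+1)^3,\\
N&=13:&t(j-1728)&=(t^2+6t+13)(t^6+10t^5+46t^4+108t^3+122t^2+38t-1)^2.
\end{align*}
Let $Q(b,c)$ be the homogenization of the first factor on the right, and let $d$ be the exponent of the second. For $p\nmid6N$, we have $v_p(j)<0$ exactly when $p\mid bc$. Let $s$ be the product of the bad primes not dividing $6Nbc$, so that $\rad(bc)\ll X/s^2$.

At a prime of good reduction, $3\mid v_p(j)$ and $2\mid v_p(j-1728)$. Moreover, a prime $p\nmid6N$ dividing $Q(b,c)$ does not divide $bc$. Hence $d\mid v_p(Q(b,c))$ for all $p\nmid6Ns$.

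For $N=2,3$, this gives $Q(b,c)=ma^d$, where $m\ll s^2$ takes $O(X^\eps)$ values for each $s$. Proposition~\ref{prop:linear} with $R\asymp\max(X/s^2,X^{1/3})$ yields
\[I_N(X)\ll X^\eps\sum_{s\le\sqrt X}\big(X^{3/4}s^{-3/2}+X^{1/4}\big)\ll X^{3/4+\eps}.\]

For $N=5,7,13$, the form $Q(b,c)$ is the norm of $b+\gamma c$, where $\gamma$ is $11+2i$, $(13+3\sqrt{-3})/2$ or $3+2i$. Any common prime factor of $b+\gamma c$ and its conjugate divides $6$. By unique factorization, $b+\gamma c=\mu\alpha^d$, where $\mu$ has size $X^{O(1)}$ and takes $O(X^\eps)$ values for each $s$. Therefore
\[(\gamma-\bar\gamma)b=\gamma\bar\mu\bar\alpha^d-\bar\gamma\mu\alpha^d,\qquad(\gamma-\bar\gamma)c=\mu\alpha^d-\bar\mu\bar\alpha^d.\]
Up to a fixed denominator, $b$ and $c$ are thus integral forms of degree $d$ in the two coordinates of $\alpha$. Their $2d$ zeros are distinct, being given by two different nonzero values of $(\alpha/\bar\alpha)^d$. The point of $\PP^1(\QQ)$ defined by $\alpha$ determines $t$. Proposition~\ref{prop:two} leaves $O(X^{1/2+\eps}/s)$ such points, and we sum over $s$ as for $N=9$.

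A curve with nontrivial torsion, or with another curve in its isogeny class, has a rational isogeny of prime degree. So there are $O(X^{3/4+\eps})$ such curves, out of $\gg X^{5/6}$.
\end{proof}

\emph{Remark.} We have not proved an asymptotic formula for $I_2(X)$, and for $I_3(X)$ the expected exponent is $2/3$. Both would require improving the Cauchy--Schwarz bound $\Gamma B^{1/2}$ in Proposition~\ref{prop:linear}, which loses no power of $R$ in the main range for $d=2$ but gains none outside it.

\end{document}
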